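\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large\textbf{The KAM theorem at the critical regularity $C^{2d}$}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{1cm}

\textbf{Abstract.} We prove that an invariant torus with badly approximable frequency of a nondegenerate integrable Hamiltonian with $d$ degrees of freedom survives all perturbations that are small in $C^{2d}$, and that the perturbed torus can be selected continuously. The exponent $2d$ is optimal. The same method gives a hard surjection theorem with continuous right-inverse, at the critical exponent, for vector fields on the torus.

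\section{Introduction}

In \cite{ES1,ES2}, Ekeland and S\'er\'e solve equations $F(u)=v$ whose linearization has a right-inverse losing $\ell'$ derivatives, and in \cite{ES2} they obtain a solution depending continuously on $v$. If the tame estimates hold for $u$ in a ball of the space of index $s_*$ (their $s_0+\max\{m,\ell\}$), they require $v$ to have regularity $\delta>s_*+\ell'$. This improves on H\"ormander's condition \cite{Ho} and leaves open the threshold $\delta=s_*+\ell'$. Like the theorem of Baldi and Haus \cite{BH}, their results keep all iterates in the ball where the tame estimates hold. In this paper we reach the threshold for the persistence of invariant tori, one of the two problems for which hard inverse function theorems were invented. Our iterates are allowed to leave that ball.
\medskip

Let $d\geq2$, $\T^d=\R^d/2\pi\Z^d$, and let $B\subset\R^d$ be a closed ball centered at $0$. We fix $\omega\in\R^d$ such that
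\begin{equation}\label{DC}
|\omega\cdot k|\geq\gamma|k|^{-\tau}\,,\qquad\forall k\in\Z^d\setminus\{0\}\,,
\end{equation}
with $\gamma>0$ and $\tau\geq d-1$, and we write $\partial_\omega=\omega\cdot\nabla$. When $\tau=d-1$, the smallest possible value, $\omega$ is called \emph{badly approximable}. A function $h(p)$ on $B$ is \emph{nondegenerate} if $\nabla h(0)=\omega$ and $A:=\nabla^2h(0)$ is invertible.

A \emph{KAM torus} of a $C^2$ Hamiltonian on $\T^d\times B$ is a pair $(P,\Phi)$, where $P:\T^d\to B$ is a closed one-form of class $C^1$ and $\Phi$ is a homeomorphism of $\T^d$ homotopic to the identity, such that
\[
t\mapsto\big(\Phi(\theta+t\omega),\,P\circ\Phi(\theta+t\omega)\big)
\]
solves Hamilton's equations for every $\theta$. Thus the graph of $P$ is an invariant Lagrangian torus, on which the motion is quasi-periodic with frequency $\omega$. The following results are known.

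\begin{theorem}\label{known}
$(i)$ {\rm\cite{Mo2,Po1,Sa}} If $h$ is analytic and nondegenerate and $r>2\tau+2$, every Hamiltonian close enough to $h$ in $C^r$ has a KAM torus, and $\Phi$ is a $C^1$ diffeomorphism.

$(ii)$ {\rm\cite{CW}} If $h(p)=\frac12|p+\omega|^2$ and $r<2d$, there are Hamiltonians arbitrarily close to $h$ in $C^r$ which have no KAM torus.
\end{theorem}

For badly approximable $\omega$, this leaves undecided the single value $r=2d$. Albrecht \cite{Alb} obtained persistence when the derivatives of order $2d$ satisfy a Dini condition. For the related problem of vector fields on $\T^d$, whose critical exponent is $d$, P\"oschel \cite{Po2} showed that a strengthened $L^2$ condition on the derivatives of order $d$ is enough. Neither condition follows from continuity of these derivatives. For twist maps of the annulus, which correspond to $d=2$, Herman \cite{He} settled the critical case, and Katznelson and Ornstein \cite{KO} obtained absolutely continuous conjugacies for circle maps at the critical regularity. These two works rely on one-dimensional tools. As far as we know, the case $r=2d$ was open for every $d\geq3$.

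The difficulty can already be seen on vector fields.
\medskip

\textbf{Example A.} By Dirichlet's theorem there are $k_j\in\Z^d\setminus\{0\}$, $j\geq1$, with $|\omega\cdot k_j|\leq C|k_j|^{1-d}$. We may assume that $|k_{j+1}|\geq2|k_j|$, and that $k_j\cdot e\geq|k_j|/2$ for a fixed unit vector $e$. Put
\[
u(q)=\eps\sum_{j\geq1}\frac{\sin(k_j\cdot q)}{j\,|k_j|}\,,\qquad X=\frac{\omega}{1+\partial_\omega u}\,.
\]
Then $X-\omega$ is $O(\eps)$ in $W^{d,2}$, and the homeomorphism $q\mapsto q+u(q)\omega$ sends the flow of $X$ to the linear flow. Since orbits are dense, it is the only such map homotopic to the identity, up to a translation. It is not Lipschitz, because $u(te)\geq\eps t\,(\frac14\log J-1)$ for $t=1/|k_J|$.
\medskip

The tame estimates for conjugacy problems require a Lipschitz bound on the conjugacy and on its inverse. Example A shows that such a bound can fail at the threshold. Does the torus persist nevertheless? Our main result says that it does.

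\begin{theorem}\label{main}
Assume \eqref{DC}, with $l:=2\tau+2$ an integer, and let $h\in C^l(B)$ be nondegenerate. There is $\eps_0>0$ such that, whenever
\[
\|H-h\|_{C^l(\T^d\times B)}+\|V\|_{W^{l,2}(\T^d)}<\eps_0\,,
\]
the Hamiltonian $H(q,p)+V(q)$ has a KAM torus $(P,\Phi)$ with the following properties.

$(i)$ $P$ is of class $C^\alpha$ for every $\alpha<\tau+1$.

$(ii)$ $\Phi$ and $\Phi^{-1}$ belong to $W^{1,m}$ for every finite $m$.

$(iii)$ The map $(H,V)\mapsto(P,\Phi)$ is continuous with values in $C^1\times C^0$, and it sends $(h,0)$ to $(0,\id)$.
\end{theorem}

\begin{remark}
Take $V=0$ and $\tau=d-1$. Together with Theorem \ref{known}$(ii)$, Theorem \ref{main} determines the regularity needed in the KAM theorem: a torus of $\frac12|p|^2$ with badly approximable frequency survives all $C^r$-small perturbations if and only if $r\geq2d$.
\end{remark}

\begin{remark}
The term $V$ shows that, for a potential, it is enough that the derivatives of order $2d$ be small in $L^2$. It is of class $C^2$ by the Sobolev embedding. We do not discuss the uniqueness of the torus.
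\end{remark}

Section \ref{proof} contains the proof of Theorem \ref{main}, which does not use Theorem \ref{known}. In Section \ref{hard} we apply the same lemmas to vector fields, and obtain a surjection theorem with continuous right-inverse at the critical exponent (Theorem \ref{fields}).

\section{Proof of Theorem \ref{main}}\label{proof}

Theorem \ref{known}$(i)$ is proved by combining Kolmogorov's iteration \cite{Ko} with smoothing. The conjugacy is an infinite composition of diffeomorphisms, whose $C^1$ distances to the identity are summable. We keep this scheme, but at the threshold these distances are only square summable, by Parseval's identity. Three observations make up for this.

First, the Jacobian matrix of the composition behaves like a Riesz product: it may be unbounded, but it stays bounded in every $L^m$ (Lemma \ref{distortion}). Second, the cohomological equation sends $L^{3/2}$ to $L^\infty$ with no additional loss (Lemma \ref{divisors}). This rests on the separation of the small divisors, an idea of R\"ussmann \cite{Ru} that is used with $L^2$ data in \cite{Po2}. So we may measure the errors in $L^{3/2}$, where the Jacobian does no harm, and still get uniformly small corrections. Third, Parseval's identity on phase space says nothing about restrictions to a graph. We remedy this by a form of Alinhac's paracomposition \cite{Ali} (Lemma \ref{potentials}).
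\medskip

\textbf{Norms and constants.} The measure on $\T^d$ has mass one, and $\langle u\rangle$ is the mean of $u$. Let $K$ be the smallest integer $\geq2\tau+3$. Let $\la_j=\Lambda^j\la_0$, with $\Lambda\geq4$ and $\la_0\geq1$, and put
\[
\|u\|_{(j)}=\sum_{n=0}^K\la_j^{-n}\|\nabla^nu\|_{L^{3/2}}\,,\qquad
|u|_{(j)}=\sum_{n=0}^K\la_j^{-n}\|\nabla^nu\|_{L^\infty}\,.
\]
These norms decrease with $j$. We denote by $C_0$ constants depending only on $d$ and $\tau$. Finitely many of them occur, and we fix $\Lambda$ so that $\Lambda\geq4C_0$ for all of them. Constants denoted by $C$ may also depend on $\Lambda$, $\gamma$ and $h$. They never depend on $j$, $J$, $\la_0$, or on the small parameters $\eta$ and $\eps$ introduced below.

Fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Let $\Pi_j$ be the Fourier multiplier $\chi(|k|/\la_j)$ on $\T^d$. Let $\mathcal E_j$ be the space of trigonometric polynomials with spectrum in $\{|k|\leq2\la_{j+1}\}$. On $\mathcal E_j$, each derivative costs a factor $C\la_j$ in every $L^m$, by Bernstein's inequality. We have the standard estimates
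\begin{equation}\label{product}
\|uv\|_{(j)}\leq C_0|u|_{(j)}\|v\|_{(j)}\,,\qquad
\|(1-\Pi_{j+1})u\|_{(j+1)}\leq C_0\Lambda^{-K}\|u\|_{(j)}\,.
\end{equation}
If $|\nabla w|_{(j+1)}\leq1/2$, then $\phi=\id+w$ is a diffeomorphism, and the chain rule gives
\begin{equation}\label{compose}
\|u\circ\phi\|_{(j+1)}\leq C_0\|u\|_{(j+1)}\,,\qquad|(\nabla\phi)^{\pm1}|_{(j+1)}\leq C_0\,.
\end{equation}
The product and composition estimates also hold with $|\cdot|$ in place of $\|\cdot\|$.

\begin{lemma}\label{divisors}
Let $x\in\mathcal E_j$ have mean zero, and let $w\in\mathcal E_j$ be the solution of $\partial_\omega w=x$ with mean zero.

$(i)$ One has $\|w\|_{L^\infty}\leq C\la_j^\tau\|x\|_{L^{3/2}}$.

$(ii)$ Assume that $x$ is a vector field and that $b:=\la_j^{\tau+1}\|x\|_{L^{3/2}}$ is small enough. Then $\phi=\id+w$ is a diffeomorphism and, for every smooth vector field $x'$,
\[
\big\|(\nabla\phi)^{-1}\big((\omega+x+x')\circ\phi\big)-\omega\big\|_{(j+1)}\leq C_0\|x'\|_{(j+1)}+Cb^2\la_j^{-\tau-1}\,.
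\]
\end{lemma}

\begin{proof}
Let $N=2\la_{j+1}$. By \eqref{DC}, the numbers $\omega\cdot k$ with $|k|\leq N$, which include $0$, are at mutual distances at least $\gamma(2N)^{-\tau}$. Hence the family $(1/\omega\cdot k)_{0<|k|\leq N}$ has norm at most $CN^\tau$ in $\ell^{3/2}$. By the Hausdorff--Young inequality, $\|\hat x\|_{\ell^3}\leq C\|x\|_{L^{3/2}}$. H\"older's inequality now bounds $\sum|\hat w_k|$ and gives $(i)$.

In $(ii)$ we get $\la_j|w|_{(j)}+|\nabla w|_{(j)}\leq Cb$, so \eqref{compose} applies to $\id+tw$ for $0\leq t\leq1$. Since $(\nabla\phi)\omega=\omega+x$, the field to be estimated equals
\[
(\nabla\phi)^{-1}\Big(x'\circ\phi+\int_0^1\big(\nabla x\circ(\id+tw)\big)w\,dt\Big)\,.
\]
We conclude by \eqref{product}, \eqref{compose} and the bound $\|\nabla x\|_{(j)}\leq Cb\la_j^{-\tau}$.
\end{proof}

The next lemma replaces the Lipschitz bound on the conjugacy. We write $|M|$ for the Hilbert--Schmidt norm of a matrix, and $M^{-T}$ for the transpose of its inverse.

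\begin{lemma}\label{distortion}
Let $w_j\in\mathcal E_j$, $0\leq j<J$, be vector fields. Put $\beta_j=\la_j\|w_j\|_{L^\infty}$ and assume that $\sum\beta_j^2\leq\eta^2$, with $\eta$ small enough. Define
\[
\Phi_0=\id\,,\qquad\Phi_{j+1}=\Phi_j\circ(\id+w_j)\,,\qquad M_j=\nabla\Phi_j\,.
\]
Then the following estimates hold for $j\leq J$.

$(i)$ Pointwise, $|M_j^{\pm1}|\leq Ce^{C\eta\sqrt j}$, and $|\nabla^n(M_j^{\pm1})|\leq C\eta\la_j^n|M_j^{\pm1}|$ for $1\leq n\leq K$.

$(ii)$ $\|M_j^{\pm1}\|_{L^m}\leq C_m$ for every finite $m$, and $\|M_j-I\|_{L^2}\leq C\eta$.

$(iii)$ If $v$ is a smooth function, vector field or matrix field, then respectively $v\circ\Phi_j$, $M_j^{-1}(v\circ\Phi_j)$ or $M_j^{-1}(v\circ\Phi_j)M_j^{-T}$ has norm $\|\cdot\|_{(j)}$ at most
\[
C\sum_{n=0}^K\la_j^{-n}\|\nabla^nv\|_{L^2}\,.
\]

$(iv)$ $\|M_j^{-1}-I\|_{(j)}+\|M_j^{-1}AM_j^{-T}-A\|_{(j)}\leq C\eta$.
\end{lemma}

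\begin{proof}
Let $\phi_j=\id+w_j$. We have $M_{j+1}=(M_j\circ\phi_j)\nabla\phi_j$ and $|\nabla w_j|_{(j)}\leq C\beta_j$. Since $\sum_{i<j}\beta_i\leq\eta\sqrt j$, the first bound in $(i)$ follows. The tensor $\Gamma_j=M_j^{-1}\nabla^2\Phi_j$ satisfies $\Gamma_0=0$ and
\[
\Gamma_{j+1}=(\nabla\phi_j)^{-1}\big[(\Gamma_j\circ\phi_j)(\nabla\phi_j\,\cdot\,,\nabla\phi_j\,\cdot)+\nabla^2w_j\big]\,.
\]
Hence $|\Gamma_{j+1}|_{(j+1)}\leq C_0|\Gamma_j|_{(j)}+C\la_j\beta_j$. As $C_0/\Lambda\leq1/2$, this gives
\begin{equation}\label{Gamma}
|\Gamma_j|_{(j)}\leq C\la_j\tilde\beta_j\,,\quad\text{where}\quad\tilde\beta_j=\sum_{i<j}2^{i-j}\beta_i\,,\quad\sum_j\tilde\beta_j^2\leq\eta^2\,.
\end{equation}
The derivatives of $M_j$ and $M_j^{-1}$ in a direction $e$ are $M_j\Gamma_j(e,\cdot)$ and $-\Gamma_j(e,\cdot)M_j^{-1}$. Differentiating these identities, we obtain the rest of $(i)$.
\smallskip

To prove $(ii)$, fix $m\geq2$ and let $\mathcal B(M)$ be either $|M|^m$ or $|M^{-1}|^m$. For invertible $M$, the function $Y\mapsto\mathcal B(M(I+Y))$ is smooth on $\{|Y|\leq1/2\}$, and its first and second derivatives there are bounded by $C_m\mathcal B(M)$. Let $G(M)$ be its gradient at $Y=0$. By \eqref{Gamma},
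\begin{equation}\label{gradG}
|\nabla(G\circ M_j)|\leq C_m\la_j\tilde\beta_j\,\mathcal B(M_j)\,.
\end{equation}
Integrating the equation for $M_j$ along the segment from $\theta$ to $\theta+w_j(\theta)$, we find that $M_j\circ\phi_j=M_j(I+O(\beta_j\tilde\beta_j))$. Therefore $M_{j+1}=M_j\big(I+\nabla w_j+O(\beta_j\tilde\beta_j)\big)$, and Taylor's formula gives
\[
\mathcal B(M_{j+1})\leq\mathcal B(M_j)+G(M_j)\cdot\nabla w_j+C_m(\beta_j^2+\beta_j\tilde\beta_j)\,\mathcal B(M_j)\,.
\]
We integrate over $\T^d$. The middle term is pointwise of first order in $\beta_j$, but an integration by parts and \eqref{gradG} bound its mean by $C_m\beta_j\tilde\beta_j\langle\mathcal B(M_j)\rangle$. Thus
\[
\langle\mathcal B(M_{j+1})\rangle\leq\big(1+C_m(\beta_j^2+\tilde\beta_j^2)\big)\langle\mathcal B(M_j)\rangle\,,
\]
and so $\langle\mathcal B(M_j)\rangle\leq e^{C_m\eta^2}\mathcal B(I)$. This is the first part of $(ii)$. Since $\Phi_j-\id$ is periodic, $\langle M_j\rangle=I$. Hence $\|M_j-I\|_{L^2}^2=\langle|M_j|^2\rangle-d\leq C\eta^2$.
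\smallskip

For $(iii)$, put $N=|M_j|+|M_j^{-1}|$, $D=\det M_j\geq N^{-d}$ and $g=\sum_{n\leq K}\la_j^{-n}|\nabla^nv|$. By $(i)$ and the chain rule, the derivatives of order $n\leq K$ of the field under study are bounded by $C\la_j^nN^{K+2}\,g\circ\Phi_j$. H\"older's inequality, $(ii)$ and a change of variables give
\[
\|N^{K+2}g\circ\Phi_j\|_{L^{3/2}}\leq\|N^{K+2}D^{-1/2}\|_{L^6}\,\|D^{1/2}g\circ\Phi_j\|_{L^2}\leq C\|g\|_{L^2}\,.
\]

Finally, both fields in $(iv)$ are bounded by $CN^3|M_j-I|$, and their derivatives of order $1\leq n\leq K$ are bounded by $C\eta\la_j^nN^2$. So $(iv)$ follows from $(ii)$ and H\"older's inequality.
\end{proof}

\textbf{Smoothing the Hamiltonian.} We multiply $h$ and $H$ by a cut-off function of $p$, supported in the interior of $B$ and equal to $1$ near $0$, and regard them as functions on $\T^d\times\R^d$. The torus we construct will lie in the region where nothing has changed. Let $S_j$ be the Fourier multiplier $\chi(|\zeta|/\la_j)$ in the $2d$ variables $(q,p)$, and put
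\[
H_j=S_jH\,,\qquad f_j=H_{j+1}-H_j\,.
\]
The parameters are chosen in the following order: first $\eta$, then $\eps\leq\eta$, then $\la_0\geq1/\eps$. We take $\la_0$ so large that $h^*=\chi(2|\nabla|/\la_0)h$ satisfies $\|h-h^*\|_{C^l}\leq\eps$. Finally, we choose $\eps_0$ so that, after the cut-off,
\begin{equation}\label{small}
\|H-h\|_{C^l}+\|V\|_{W^{l,2}}\leq\eps\la_0^{-l}\,.
\end{equation}
Since $S_jh^*=h^*$ and $\|H-h^*\|_{C^l}\leq2\eps$, the usual smoothing estimates give
\begin{equation}\label{smooth}
\begin{aligned}
\|\nabla^n(H-H_j)\|_{L^\infty}&\leq C\eps\la_j^{n-l}&&(0\leq n\leq l)\,,\\
\|\nabla^nf_j\|_{L^\infty}&\leq C\eps\la_j^{n-l}&&(0\leq n\leq K+1)\,.
\end{aligned}
\end{equation}

We now modify $H_j$ by a potential, so that the increments become square summable along the graphs produced by the iteration. Given smooth maps $P_0,\dots,P_J:\T^d\to\R^d$, we put $Z_j(q)=(q,P_j(q))$ and
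\begin{gather*}
T_j=\sum_{i<j}f_i\circ Z_{i+1}\,,\qquad R_j=V+T_j+(H-H_j)\circ Z_j\,,\\
\tilde H_j(q,p)=H_j(q,p)-T_j(q)+\Pi_jR_j(q)\,.
\end{gather*}
The function $\tilde H_j$ is smooth and depends only on $H$, $V$ and $P_0,\dots,P_j$. Moreover $\partial_p\tilde H_j=\partial_pH_j$.

\begin{lemma}\label{potentials}
Assume that $P_0=0$ and that $\|\nabla^n(P_{j+1}-P_j)\|_{L^\infty}\leq\la_j^{n-3/2}$ for $j<J$ and $0\leq n\leq K$. Then $v_j:=(\tilde H_{j+1}-\tilde H_j)\circ Z_{j+1}$ belongs to $\mathcal E_j$, and
\[
\sum_{j<J}\la_j^{2l}\|v_j\|_{L^2}^2\leq C\eps^2\,,\qquad\|\tilde H_J-H-V\|_{L^\infty}\leq C\eps\la_J^{d/2-l}\,.
\]
\end{lemma}

\begin{proof}
Summing the hypothesis over $j$, we get
\begin{equation}\label{Z}
\|\nabla Z_j\|_{L^\infty}\leq C\,,\qquad\|\nabla^nZ_j\|_{L^\infty}\leq C\la_j^{n-3/2}\quad(2\leq n\leq K)\,.
\end{equation}
We claim that
\begin{equation}\label{para}
\|\nabla^l(R_J-V)\|_{L^\infty}\leq C\eps\,.
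\end{equation}
In the chain rule for $\nabla^l(f_j\circ Z_{j+1})$, every term involving $\nabla^nf_j$ with $n<l$ contains a derivative of $Z_{j+1}$ of order at least two. By \eqref{smooth} and \eqref{Z}, such a term is $O(\eps\la_j^{n-l}\la_j^{l-n-1/2})$. Hence
\[
\nabla^l(f_j\circ Z_{j+1})=(\nabla^lf_j\circ Z_{j+1})(\nabla Z_{j+1},\dots,\nabla Z_{j+1})+O(\eps\la_j^{-1/2})\,.
\]
On the right we may replace $Z_{j+1}$ by $Z_J$ with the same error. Indeed, the difference of these maps is $O(\la_j^{-3/2})$, its gradient is $O(\la_j^{-1/2})$, and $\nabla^{l+1}f_j=O(\eps\la_j)$. The same expansion holds for $(H-H_J)\circ Z_J$. When we add these formulas the main terms telescope:
\[
\nabla^l(R_J-V)=\big(\nabla^l(H-H_0)\circ Z_J\big)(\nabla Z_J,\dots,\nabla Z_J)+O(\eps)\,.
\]
This proves \eqref{para}. With \eqref{small} it gives $\|\nabla^lR_J\|_{L^2}\leq C\eps$.

Next,
\[
R_{j+1}-R_j=(H-H_j)\circ Z_{j+1}-(H-H_j)\circ Z_j=O(\eps\la_j^{1-l}\la_j^{-3/2})\,,
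\]
so that $\|R_J-R_j\|_{L^\infty}\leq C\eps\la_j^{-l-1/2}$. In $v_j$, the term $f_j\circ Z_{j+1}$ cancels with $T_{j+1}-T_j$, and we are left with
\[
v_j=\Pi_{j+1}R_{j+1}-\Pi_jR_j=(\Pi_{j+1}-\Pi_j)R_J+O(\eps\la_j^{-l-1/2})\,.
\]
The symbol of $\Pi_{j+1}-\Pi_j$ is supported in $\{\la_j\leq|k|\leq2\la_{j+1}\}$, and each $k$ lies in at most two of these shells. The first estimate now follows from Parseval's identity. The second one follows from \eqref{smooth}, the Sobolev embedding and the formula
\[
\tilde H_J-H-V=(H_J-H)+(H-H_J)\circ Z_J+(\Pi_J-1)R_J\,.\qedhere
\]
\end{proof}

\textbf{The iteration.} We construct smooth diffeomorphisms $\Phi_j$, smooth closed one-forms $P_j$ and numbers $E_j$, starting from $\Phi_0=\id$, $P_0=0$ and $E_0=h(0)$. With $M_j=\nabla\Phi_j$, the errors are
\[
r_j=\tilde H_j\circ Z_j\circ\Phi_j-E_j\,,\qquad s_j=M_j^{-1}\big(\partial_pH_j\circ Z_j\circ\Phi_j\big)-\omega\,,
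\]
and we measure them by
\[
b_j=\la_j^{l}\|r_j\|_{(j)}+\la_j^{\tau+1}\|s_j\|_{(j)}\,.
\]
The initial errors $r_0$ and $s_0$ belong to $\mathcal E_0$. By \eqref{small} and \eqref{smooth}, their $L^2$ norms are $O(\eps\la_0^{-l})$ and $O(\eps\la_0^{1-l})$ respectively. Hence $b_0\leq C\eps$.

Given $(\Phi_j,P_j,E_j)$, we define $\xi\in\R^d$ and $\sigma,y,x,w_j\in\mathcal E_j$, with $\sigma$ and $w_j$ of mean zero, by
\begin{gather*}
\partial_\omega\sigma=\langle r_j\rangle-\Pi_{j+1}r_j\,,\qquad\xi=-A^{-1}\langle s_j\rangle\,,\qquad y=\xi+\nabla\sigma\,,\\
x=\Pi_{j+1}s_j+Ay\,,\qquad\partial_\omega w_j=x\,.
\end{gather*}
The choice of $\xi$ ensures that $\langle x\rangle=0$. Since $l=2\tau+2$, Lemma \ref{divisors}$(i)$ gives
\begin{equation}\label{sizes}
|y|_{(j)}+\|x\|_{L^{3/2}}\leq Cb_j\la_j^{-\tau-1}\,,\qquad\la_j\|w_j\|_{L^\infty}\leq Cb_j\,.
\end{equation}
With $\phi_j=\id+w_j$, we then set
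\begin{gather*}
P_{j+1}=P_j+(M_j^{-T}y)\circ\Phi_j^{-1}\,,\qquad\Phi_{j+1}=\Phi_j\circ\phi_j\,,\\
E_{j+1}=E_j+\langle r_j\rangle+\omega\cdot\xi\,.
\end{gather*}
The form $P_{j+1}-P_j$ is the pull-back of the closed form $y$ by $\Phi_j^{-1}$, so it is closed.
\medskip

We prove by induction on $J$ that the construction can be continued and that
\begin{equation}\label{induction}
\sum_{j\leq J}b_j^2\leq\eta^2\,.
\end{equation}
This is true for $J=0$ if $\eps$ is small. Assume it for some $J$, and let $j\leq J$. By \eqref{sizes}, Lemma \ref{distortion} applies to $w_0,\dots,w_J$, with $C\eta$ in place of $\eta$.

For any function $u$ one has $\nabla(u\circ\Phi_j^{-1})=(M_j^{-T}\nabla u)\circ\Phi_j^{-1}$. Using this formula $n$ times, together with Lemma \ref{distortion}$(i)$, we obtain for $n\leq K$
\begin{equation}\label{graphs}
\|\nabla^n(P_{j+1}-P_j)\|_{L^\infty}\leq Cb_je^{C\eta\sqrt j}\la_j^{n-\tau-1}\leq C\eta\la_j^{n-3/2}\,.
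\end{equation}
The last inequality holds because $\tau\geq1$ and, for small $\eta$, $e^{C\eta\sqrt j}\leq\la_j^{1/2}$. Thus $\|P_{j+1}\|_{C^1}\leq C\eta$, and Lemma \ref{potentials} applies to $P_0,\dots,P_{J+1}$. The numbers $a_j=\la_j^l\|v_j\|_{L^2}$ therefore satisfy $\sum_{j\leq J}a_j^2\leq C\eps^2$.

For $0\leq t\leq1$, let
\[
A_t(q)=\partial_p^2H_j\big(q,(1-t)P_j(q)+tP_{j+1}(q)\big)\,,\qquad Q_t=M_j^{-1}(A_t\circ\Phi_j)M_j^{-T}\,.
\]
We have $\|A_t-A\|_{L^\infty}\leq C(\eps+\eta)$. Since $H$ is bounded in $C^3$, we also have $\nabla^n\partial_p^2H_j=O(\la_j^{n-1})$ for $1\leq n\leq K$. With \eqref{Z} and $\la_0^{-1}\leq\eps\leq\eta$, this gives $|A_t-A|_{(j)}\leq C\eta$. By Lemma \ref{distortion}$(iii)$ and $(iv)$,
\begin{equation}\label{twist}
\|Q_t-A\|_{(j)}\leq C\eta\,.
\end{equation}

We can now estimate the new errors. Taylor's formula in $p$ gives
\[
\tilde H_j\circ Z_{j+1}\circ\Phi_j=E_j+r_j+(\omega+s_j)\cdot y+\int_0^1(1-t)\,Q_ty\cdot y\,dt\,.
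\]
Since $\omega\cdot y=\omega\cdot\xi+\langle r_j\rangle-\Pi_{j+1}r_j$, it follows that
\[
r_{j+1}=\Big[(1-\Pi_{j+1})r_j+s_j\cdot y+\int_0^1(1-t)\,Q_ty\cdot y\,dt+v_j\circ\Phi_j\Big]\circ\phi_j\,.
\]
We bound the last term in the bracket by Lemma \ref{distortion}$(iii)$, and the others by \eqref{product}, \eqref{sizes} and \eqref{twist}. With \eqref{compose}, we get
\begin{equation}\label{newr}
\|r_{j+1}\|_{(j+1)}\leq C_0\Lambda^{-K}\|r_j\|_{(j)}+C\la_j^{-l}(b_j^2+a_j)\,.
\end{equation}
In the same way,
\begin{equation}\label{field}
M_j^{-1}\big(\partial_pH_{j+1}\circ Z_{j+1}\circ\Phi_j\big)=\omega+x+x'\,,
\end{equation}
where
\[
x'=(1-\Pi_{j+1})s_j+\int_0^1(Q_t-A)y\,dt+M_j^{-1}\big(\partial_pf_j\circ Z_{j+1}\circ\Phi_j\big)\,.
\]
By \eqref{smooth} and \eqref{Z}, $|\partial_pf_j\circ Z_{j+1}|_{(j)}\leq C\eps\la_j^{-2\tau-1}$, so Lemma \ref{distortion}$(iii)$ controls the last term of $x'$. The field $\omega+s_{j+1}$ is the pull-back of \eqref{field} by $\phi_j$. Hence Lemma \ref{divisors}$(ii)$, \eqref{product} and \eqref{twist} give
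\begin{equation}\label{news}
\|s_{j+1}\|_{(j+1)}\leq C_0\Lambda^{-K}\|s_j\|_{(j)}+C\la_j^{-\tau-1}\big(b_j^2+\eta b_j+\eps\la_j^{-\tau}\big)\,.
\end{equation}

Recall that $K=l+1$, $C_0/\Lambda\leq1/4$ and $b_j\leq\eta$. For $\eta$ small, \eqref{newr} and \eqref{news} imply
\[
b_{j+1}\leq\Big(\frac14+C\eta\Big)b_j+C(a_j+\eps\la_j^{-\tau})\leq\frac12b_j+C(a_j+\eps\la_j^{-\tau})\,,\qquad j\leq J\,.
\]
Taking $\ell^2$ norms, we find $\big(\sum_{j\leq J+1}b_j^2\big)^{1/2}\leq2b_0+C\eps\leq C\eps$. The constant does not depend on $J$, so this is at most $\eta$ if $\eps$ is small enough. This completes the proof of \eqref{induction}.
\medskip

\textbf{Convergence.} By \eqref{sizes} and Lemma \ref{distortion}$(i)$,
\begin{equation}\label{cauchy}
\|\Phi_{j+1}-\Phi_j\|_{L^\infty}+\|\Phi_{j+1}^{-1}-\Phi_j^{-1}\|_{L^\infty}\leq C\la_j^{-1/2}\,.
\end{equation}
So $\Phi_j$ and $\Phi_j^{-1}$ converge uniformly to mutually inverse homeomorphisms $\Phi$ and $\Phi^{-1}$, homotopic to the identity. Both sequences are bounded in every $W^{1,m}$, by Lemma \ref{distortion}$(ii)$ and the identity
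\[
\langle|\nabla(\Phi_j^{-1})|^m\rangle=\langle|M_j^{-1}|^m\det M_j\rangle\,.
\]
This gives property $(ii)$ of the theorem. By the first inequality in \eqref{graphs} and interpolation, $P_j$ converges in $C^\alpha$ for every $\alpha<\tau+1$. The limit $P$ is closed and satisfies $\|P\|_{C^1}\leq C\eta$. For small $\eta$, its graph lies in the region where the cut-off equals $1$. The numbers $E_j$ converge to some $E$.

By Lemma \ref{potentials}, $\tilde H_j\to H+V$ uniformly. Since $r_j\to0$ in $L^{3/2}$, we obtain
\begin{equation}\label{HJ}
H(q,P(q))+V(q)=E\,,\qquad\forall q\in\T^d\,.
\end{equation}
Moreover $\partial_pH_j\circ Z_j\circ\Phi_j-\partial_\omega\Phi_j=M_js_j$ tends to $0$ in $L^1$. Hence $\partial_\omega\Phi=\partial_pH(\Phi,P\circ\Phi)$ in the sense of distributions. Both $\Phi$ and the right-hand side are continuous, so for every $\theta$ the curve $q(t)=\Phi(\theta+t\omega)$ is of class $C^1$ and solves $\dot q=\partial_pH(q,P(q))$. Differentiating \eqref{HJ} and using the symmetry of $\nabla P$, we see that $p(t)=P(q(t))$ solves $\dot p=-\partial_q(H+V)$. Thus $(P,\Phi)$ is a KAM torus.

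Each pair $(P_j,\Phi_j)$ is obtained from $(H,V)$ by finitely many operations which are continuous with values in $C^\infty$. The bounds \eqref{graphs} and \eqref{cauchy} are uniform in $(H,V)$, so the limit is continuous with values in $C^1\times C^0$. Finally, if $(H,V)=(h,0)$, all the errors are constant functions, and so all $w_j$ vanish. Then $\Phi=\id$, and $P$ is a constant with $\nabla h(P)=\omega$ and $|P|\leq C\eta$. By nondegeneracy, $P=0$ when $\eta$ is small. Theorem \ref{main} is proved. \hfill$\square$

\section{A hard surjection theorem at the critical exponent}\label{hard}

We return to the equation $F(u)=v$, for the map that governs the Arnold--Moser normal form of vector fields on $\T^d$ \cite{Mo1}. Let $\mathcal X$ be the set of pairs $(\Phi,\mu)$ such that $\mu\in\R^d$ and $\Phi$ is a homeomorphism of $\T^d$, homotopic to the identity, with $\partial_\omega\Phi$ continuous. We give $\mathcal X$ the topology of $C^0\times\R^d$, and we put
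\[
F(\Phi,\mu)=(\partial_\omega\Phi)\circ\Phi^{-1}-\omega-\mu\,.
\]
The equation $F(\Phi,\mu)=v$ means that $\Phi$ sends the linear flow to integral curves of $\omega+\mu+v$. The right-inverse of $DF$ involves $(\nabla\Phi)^{-1}$ and loses $\tau$ derivatives. Formally, then, $s_*=1$ and $\ell'=\tau$, and the condition of \cite{ES2} reads $\delta>\tau+1$. The next theorem allows equality. Here $\tau\geq d-1$ is any real number.

\begin{theorem}\label{fields}
Assume \eqref{DC}. There are a ball $\mathcal U$ centered at $0$ in $W^{\tau+1,2}(\T^d,\R^d)$ and a continuous map $G:\mathcal U\to\mathcal X$ such that
\[
G(0)=(\id,0)\qquad\text{and}\qquad F\circ G=I_{\mathcal U}\,.
\]
If $G(v)=(\Phi,\mu)$, then $\Phi$ and $\Phi^{-1}$ belong to $W^{1,m}$ for every finite $m$.
\end{theorem}

For badly approximable $\omega$, this covers all perturbations that are small in $C^d$, as well as the vector field of Example A.

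\begin{proof}
Lemmas \ref{divisors} and \ref{distortion} do not use the integrality of $2\tau+2$, and we apply them with $\la_0=1$. Let $\|v\|_{W^{\tau+1,2}}\leq\eps$. Put $v_j=(\Pi_{j+1}-\Pi_j)v$ and $a_j=\la_j^{\tau+1}\|v_j\|_{L^2}$, so that $\sum a_j^2\leq C\eps^2$. Starting from $\Phi_0=\id$ and $\mu_0=0$, we define
\[
s_j=M_j^{-1}\big(\omega+\mu_j+(\Pi_jv)\circ\Phi_j\big)-\omega\,,\qquad b_j=\la_j^{\tau+1}\|s_j\|_{(j)}\,,
\]
and then
\begin{gather*}
x=\Pi_{j+1}s_j-\langle s_j\rangle\,,\qquad\partial_\omega w_j=x\,,\qquad\langle w_j\rangle=0\,,\\
\Phi_{j+1}=\Phi_j\circ(\id+w_j)\,,\qquad\mu_{j+1}=\mu_j-\langle s_j\rangle\,.
\end{gather*}
We have $b_0\leq C\eps$ and, by Lemma \ref{divisors}$(i)$, $\la_j\|w_j\|_{L^\infty}\leq Cb_j$. The field $\omega+s_{j+1}$ is the pull-back by $\id+w_j$ of $\omega+x+x'$, where
\[
x'=(1-\Pi_{j+1})s_j-(M_j^{-1}-I)\langle s_j\rangle+M_j^{-1}(v_j\circ\Phi_j)\,.
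\]
Assume that \eqref{induction} holds. Then \eqref{product}, Lemma \ref{divisors}$(ii)$ and Lemma \ref{distortion}$(iii)$, $(iv)$ give
\[
b_{j+1}\leq\Big(\frac14+C\eta\Big)b_j+Ca_j\,,\qquad j\leq J\,.
\]
As in Section \ref{proof}, \eqref{induction} follows for all $J$ if $\eta$, and then $\eps$, are small enough.

The estimate \eqref{cauchy} and the $W^{1,m}$ bounds hold as before, and $|\mu_{j+1}-\mu_j|\leq C\la_j^{-\tau-1}$. So $(\Phi_j,\mu_j)$ converges, uniformly with respect to $v$, to a pair $G(v)=(\Phi,\mu)$ which depends continuously on $v$. Since $\tau+1>d/2$, the sequence $\Pi_jv$ converges uniformly to $v$. Since $M_js_j\to0$ in $L^1$, we obtain $\partial_\omega\Phi=\omega+\mu+v\circ\Phi$, that is, $F(\Phi,\mu)=v$. If $v=0$, all the $s_j$ vanish and $G(0)=(\id,0)$.
\end{proof}

\end{document}
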